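# SMALL EIGENVALUES, SCALAR CURVATURE AND ALMOST FLAT MANIFOLDS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We prove an almost flat manifold theorem for scalar curvature. A closed aspherical $n$-manifold with $\mathrm{Scal}\ge-\varepsilon(n,k)\lambda_k$, where $\lambda_k$ is the $k$-th positive Laplace eigenvalue, is homeomorphic to an infranilmanifold. This follows from a lower bound for the invariant of Bär and Dahl which counts the small eigenvalues of $\Delta+c\cdot\mathrm{Scal}$. For $c>1/4$ we show that the invariant is infinite for every aspherical manifold whose fundamental group is not virtually nilpotent, and we compute it for all oriented 3-manifolds.

## 1. INTRODUCTION

The letters $M$ and $N$ always denote closed connected manifolds of dimension $n\ge3$. For a Riemannian metric $g$ on $M$ and a constant $c>0$ consider
$$L^c_g=\Delta_g+c\cdot\mathrm{Scal}_g,\qquad \Delta_g=d^*d,$$
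with eigenvalues $\mu_0\le\mu_1\le\dots$. The value $c_n=\frac{n-2}{4(n-1)}$ gives the Conformal Laplacian. Bär and Dahl [1] measure the failure of $M$ to carry positive scalar curvature as follows.

**Definition 1.1.** Let $\kappa_c(M)\in\mathbb N_0\cup\{\infty\}$ be the least $k$ for which some sequence of metrics has $\mu_k=1$ and $\mu_i\to0$ for all $i<k$.

They prove that $\kappa_c$ vanishes identically for $c<c_n$, and that $\kappa=\kappa_{c_n}$ is bounded below by a multiple of the $\hat A$-genus on spin manifolds. For simply connected spin manifolds of a given dimension $n\ge5$ it is finite and depends only on the $\alpha$-genus. This leaves open how the fundamental group, the other main source of obstructions to positive scalar curvature, enters the count. We will see that for $c>1/4$ it enters through nilpotency.

**Definition 1.2.** Let $N_1,\dots,N_a$ be aspherical $n$-manifolds, $a\ge1$, and put $B=N_1\vee\dots\vee N_a$. The universal cover $\widetilde B$ consists of copies of the $\widetilde N_s$ joined at points. We say that $M^n$ *dominates* $N_1,\dots,N_a$ if there is a map $F:M\to B$ such that the covering $\widetilde M=F^*\widetilde B$ is spin and the proper map $\widetilde F:\widetilde M\to\widetilde B$ has non-zero degree over a copy of each $\widetilde N_s$.

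Every aspherical manifold dominates itself, whether or not it is spin or orientable. If $X$ is spin, then $N_1\#\cdots\#N_a\#X$ dominates $N_1,\dots,N_a$. A spin manifold dominates each oriented aspherical manifold to which it maps with non-zero degree.

**Theorem 5.1.** *For $n\ge3$, $k\ge0$ and $c>1/4$ there is $\varepsilon=\varepsilon(n,k,c)>0$ with the following property. Suppose that $M^n$ dominates $N_1,\dots,N_a$ and has a metric with*
$$\mu_k(L^c_g)>0,\qquad \mu_0(L^c_g)\ge-\varepsilon\,\mu_k(L^c_g).$$
*Then $a\le k$, and each $N_s$ has virtually nilpotent fundamental group and is homeomorphic to an infranilmanifold.*

For the ordinary Laplacian, with eigenvalues $0=\lambda_0<\lambda_1\le\dots$, this gives

**Corollary 5.2.** *For $n\ge3$ and $k\ge1$ there is $\varepsilon(n,k)>0$ such that every closed aspherical Riemannian $n$-manifold with*
$$\mathrm{Scal}\ge-\varepsilon(n,k)\,\lambda_k$$
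*is homeomorphic to an infranilmanifold.*

On all other aspherical manifolds, therefore, $\mathrm{Scal}\ge-1$ implies the universal bound $\lambda_k\le C(n,k)$. By Cheeger's inequality the isoperimetric constant is then at most $C(n)$.

Gromov [7] and Ruh [15] characterize infranilmanifolds by the condition $|\sec|\cdot\mathrm{diam}^2\le\varepsilon(n)$. Virtual nilpotency of the fundamental group was obtained from $\sec\cdot\mathrm{diam}^2\ge-\varepsilon(n)$ by Fukaya and Yamaguchi [6], and from $\mathrm{Ric}\cdot\mathrm{diam}^2\ge-\varepsilon(n)$ by Kapovitch and Wilking [9]. Each of these conditions bounds $\lambda_1\cdot\mathrm{diam}^2$ from below [11]. So for aspherical manifolds Corollary 5.2 extends their topological conclusion to scalar curvature, and every infranilmanifold has metrics satisfying its hypothesis. We replace the diameter by an eigenvalue because distances can be shortened drastically at an arbitrarily small cost in scalar curvature [10].

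The case $k=0$ of Theorem 5.1 says that aspherical manifolds have no metric of positive scalar curvature. This was recently proved by OpenAI [13], and extended to higher $\hat A$-genera by Ma, Wang, Xie, Yu and Zhu [12]. Section 3 builds on their method. Upper bounds for the bottom of the spectrum of the *universal cover* in terms of scalar curvature are due to Davaux [3], see also Wang and Zhu [18]. They do not bound the eigenvalues of the closed manifold.

Together with the surgery theorem of [1], Theorem 5.1 gives exact values.

**Corollary 5.3.** *Let $c>1/4$ and $M=N_1\#\cdots\#N_a\#X$, where the $N_s$ are oriented and aspherical and $X$ is a closed spin manifold of positive scalar curvature. If all $N_s$ are infranilmanifolds, then $\kappa_c(M)=a$. If some $\pi_1(N_s)$ is not virtually nilpotent, then $\kappa_c(M)=\infty$.*

By geometrization this computes $\kappa_c$ for all closed oriented 3-manifolds. Some restriction on $c$ is needed, since Theorem 5.1 fails for $c=c_n$ (Proposition 6.1).

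The idea of the proof is the following. The spectral gap splits $M$ into at most $k$ pieces. Over each piece we look at the least volume of a domain in $\widetilde M$ with a given Dirichlet eigenvalue. If this volume varies boundedly, we find an approximate group, and the piece has virtually nilpotent monodromy by a theorem of Breuillard, Green and Tao [2]. If it jumps, we find a non-negative approximate eigenfunction, and stretching the metric along its translates increases the scalar curvature. A relative index obstruction then shows that each $N_s$ must be accounted for by a piece of the first kind.

Section 2 contains the deformations of the metric and Section 3 the index obstruction. The pieces are studied in Section 4. Section 5 proves the results stated above, and Section 6 discusses their limits.

## 2. STRETCHING THE METRIC

All measures are smooth and positive. For $m=e^{-f}dV_g$ let $\operatorname{div}_m$ be the divergence with respect to $m$, let $\Delta_m=-\operatorname{div}_m\nabla$, and let
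$$S(g,m)=\mathrm{Scal}_g-2\Delta_gf-|df|^2$$
be Perelman's weighted scalar curvature [14]. For compactly supported $u$ and positive $\varphi$ one has
$$\int(4|du|^2+S(g,m)u^2)\,dm=\int(4|dw|^2+\mathrm{Scal}_g\,w^2)\,dV_g,\qquad w=ue^{-f/2},\tag{1}$$
$$S(g,\varphi m)-S(g,m)=2\varphi^{-1}\Delta_m\varphi+|d\log\varphi|^2=4\varphi^{-1/2}\Delta_m\varphi^{1/2}.\tag{2}$$
If $Y$ is a vector field on a closed manifold, then $4\Delta_m-2\operatorname{div}_mY+|Y|^2$ has the non-negative quadratic form $\int|2\nabla u+uY|^2dm$. By (2) its first eigenfunction yields a measure $m'$ with
$$S(g,m')\ge S(g,m)+2\operatorname{div}_mY-|Y|^2.\tag{3}$$

Let $u$ be a smooth function and $p\ge1$ an odd integer. Put $q=|du|$, $\nu=\nabla u/q$ and
$$\theta=\frac q{\sqrt{1+q^2}},\qquad Z=\theta^p\nu,\qquad W=(1-\theta^{2p})^{-1/2},\qquad H=\operatorname{div}_mZ.$$
The field $Z$ is smooth everywhere. The *stretched metric* $\hat g$ is defined by $\hat g^{-1}=g^{-1}-Z\otimes Z$. It satisfies
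$$g\le\hat g\le W^2g,\qquad |du|^2_{\hat g}=q^2/W^2=\theta^2+\theta^4+\dots+\theta^{2p}\le p.\tag{4}$$
For $p=1$ it is the graph metric $g+du^2$, and the next lemma is then a weighted form of an identity of Schoen and Yau [16].

**Lemma 2.1.** *Define $G$ by*
$$S(\hat g,m)=S(g,m)+G+2\operatorname{div}_m(HZ)-H^2.$$
*Then $G\ge W^2(\nu\theta^p)^2$ where $q>0$. If $p=1$, then everywhere*
$$G\ge W^{-4}|\nabla^2u|^2,\qquad |d\log W|^2_{\hat g}\le2G\log W.$$

*Proof.* Near a point with $q>0$ write $g=q^{-2}du^2+g_u$ and $m=du\cdot m_u$, with metrics $g_u$ and measures $m_u$ on the level sets. Let $A$ be their second fundamental form, let $\nabla^\top$ be the gradient along them, and put $h=\operatorname{div}_m\nu$. Inserting
$$\mathrm{Scal}_g=\mathrm{Scal}_{g_u}-|A|^2-(\operatorname{tr}A)^2-2\nu(\operatorname{tr}A)+2q\,\Delta_{g_u}q^{-1}$$
into the definition of $S$ gives
$$S(g,m)=S(g_u,m_u)-|\nabla^\top\log q|^2-|A|^2+h^2-2\operatorname{div}_m(h\nu).$$
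Passing to $\hat g$ preserves the first term, divides $q$, $\nu$ and $A$ by $W$, and replaces $h$ by $\hat h=\operatorname{div}_m(\nu/W)$. From $W^{-2}+\theta^{2p}=1$ we get $\hat h\nu/W+HZ=h\nu$ and $\hat h^2+H^2=h^2+W^2(\nu\theta^p)^2$. Hence
$$G=\theta^{2p}|A|^2+W^2(\nu\theta^p)^2+|\nabla^\top\log q|^2-|\nabla^\top\log(q/W)|^2.$$
Both $W$ and $q/W$ increase with $q$, so the last two terms have non-negative sum. For $p=1$ the formula reads
$$G=W^{-2}q^2|A|^2+W^{-4}(\nu q)^2+(W^{-2}+W^{-4})|\nabla^\top q|^2.$$
Now use $|\nabla^2u|^2=q^2|A|^2+(\nu q)^2+2|\nabla^\top q|^2$, $d\log W=\theta\,dq/W$ and $\theta^2\le2\log W$. The two inequalities are trivial in the interior of $\{q=0\}$, and so hold everywhere by continuity. □

**Lemma 2.2.** *Let $h$ be a smooth bijection from an open interval onto $\mathbb R$ with $h'>0$ and $h(0)=0$. For each smooth function $b$ on a closed manifold the equation*
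$$\operatorname{div}_m\frac{\nabla u}{\sqrt{1+|du|^2}}=h(u-b)$$
*has a smooth solution, and $u\ge\min b$.*

*Proof.* Use the continuity method with data $sb$, $0\le s\le1$. The linearization is invertible because $h'>0$. At the extrema of $u-sb$ the equation bounds $|h(u-sb)|$. Let $p=1$ in the notation above. By the Jacobi equation for vertical translations, the weighted Laplacian of the graph of $u$ maps $1/W$ to
$$\big(|A_{\rm graph}|^2+(\mathrm{Ric}+\nabla^2f)(Z,Z)+Z(H)\big)/W.$$
At a maximum of $W$ this bounds $Z(H)=h'\cdot(q^2/W-s\,db(Z))$ from above, which bounds $q$. Uniformly elliptic theory gives the remaining estimates. The last claim follows by evaluating the equation at a minimum of $u$. □

That one can make many functions arbitrarily flat at a small cost in scalar curvature was discovered in [13], see also [12, Section 4]. We give a short proof of a version which suffices here.

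**Proposition 2.3.** *Let $(K,g)$ be a compact $n$-manifold with boundary, with a measure $m$. Let $b_1,\dots,b_J\ge0$ be smooth functions with $|db_j|\le\ell$. Suppose that no point lies in more than $2^p$ of their supports, where $p\ge3$ is odd. Then for each $\delta>0$ there are a metric $g'\ge g$, a measure $m'$ and smooth functions $b_j'$ with*
$$(b_j-1)_+\le b_j'\le b_j,\qquad|db_j'|_{g'}\le\delta,\qquad S(g',m')\ge S(g,m)-C_np^{3/2}\ell^2.$$

*Proof.* Extend the data to a closed manifold. Equations are solved there, and estimates are claimed on $K$.

Fix $r>0$. We first describe one round, in which the functions are treated one after the other. Let $|\cdot|_*$ be the norm at the start of the round, let $(g,m)$ be the current data, and let $b$ be the next function. Put $\Lambda=15p\ell/r$. By Lemma 2.2 we can solve
$$\operatorname{div}_m(\theta\nu)=h:=\Lambda\tan\frac{\pi(\tilde b-b)}{2r},\qquad\text{where }\tilde b=\frac{\ell u}{4\sqrt p}.$$
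Stretch $g$ with the exponent $p$. Then $|\tilde b-b|<r$, and $|d\tilde b|_{\hat g}\le\ell/4$ by (4). Put
$$x=\theta^{p-1}\nu\theta,\qquad y=\theta^{p-1}h,\qquad\eta=\frac1{2p-1},\qquad\alpha=\frac W{W+1}+\frac\eta W.$$
Thus $\nu\theta^p=px$ and $H=y+(p-1)x$. Apply (3) to $\hat g$ and $Y=(\alpha y-H)Z$. Where $q=0$ there is no loss in $S$. Elsewhere, by Lemma 2.1, the total change of $S$ is at least
$$W^2p^2x^2-H^2+2\operatorname{div}_m(\alpha yZ)-(W^2-1)(\alpha y-H)^2.\tag{5}$$
The equation for $u$ gives
$$\operatorname{div}_m(\alpha yZ)=\alpha y^2+\alpha\theta^{2p-1}\nu h+\big((2p-2)\alpha+pW(W^2-1)\partial_W\alpha\big)xy.$$
Collecting terms, (5) equals
$$\eta^{-1}W^2x^2+2\Big(\frac{W-1}{W+1}+\frac1{W^2}-\eta\Big)Wxy+(2\eta-\eta^2\theta^{2p})y^2+2\alpha\theta^{2p-1}\nu h.$$
The large bracket lies in $[-1,1]$. So the first three terms add up to at least $(\eta-\eta^2)y^2\ge\theta^{2p-1}h^2/3p$. Moreover $0<2\alpha\le3$ and
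$$\nu h\ge-\frac{\pi\ell}{2r}\Big(\Lambda+\frac{h^2}\Lambda\Big)\Big(|\nu|_*-\frac q{4\sqrt p}\Big)_+,\qquad|\nu|_*\le1.$$
By the choice of $\Lambda$ the term containing $h^2$ is absorbed. The remaining loss is at most $75p\,\ell^2r^{-2}\,\theta^{2p-1}(|\nu|_*-q/4\sqrt p)_+$, and there is no loss outside $\operatorname{supp}b$. Distinguishing $q\ge1$ and $q\le1$, we can bound the loss by
$$Cp\,\ell^2r^{-2}\big(\sqrt p\,|Z|_*^2+2^{-p}1_{\operatorname{supp}b}\big).$$
Each step subtracts $Z\otimes Z$ from the inverse metric. Hence the sum of $|Z|_*^2$ over the round is at most $n$, and the round costs at most $C_np^{3/2}\ell^2r^{-2}$.

Finally compose each $\tilde b$ with a smooth 1-Lipschitz function lying between $(s-2r)_+$ and $(s-r)_+$. The result lies between $(b-3r)_+$ and $b$. Now perform rounds with $4^{-i}\ell$ in place of $\ell$ and with $r=2^{-i}/6$, for $i=0,1,\dots$, until the gradients are below $\delta$. The losses form a geometric series. □

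The dimension will enter the proof of Theorem 5.1 through the following inequality.

**Lemma 2.4.** *Let $U\ge0$ be a smooth function on a Riemannian $n$-manifold and let $\lambda>0$. There is a locally Lipschitz vector field $Y$ with $|Y|\le C|dU|^2$ such that almost everywhere*
$$|\nabla^2U|^2\ge\Big(1+\frac2n\Big)\lambda|dU|^2+\operatorname{div}Y-C(\Delta U-\lambda U)^2,\qquad C=C(n,\lambda).$$

*Proof.* By scaling let $\lambda=1$. Put $q=|dU|$ and $Y=\Theta\nabla U$, where $\Theta$ is the maximum of $2sq-s^2U$ over $0\le s\le2\sqrt n$. It suffices to consider points with $q>0$. There the maximum is attained at $s=\min(q/U,2\sqrt n)$, and $0\le\Theta\le2sq$. With $x=\nabla^2U(\nu,\nu)$ we have $\operatorname{div}Y=-\Theta\Delta U+2sqx-s^2q^2$. Therefore
$$\begin{aligned}|\nabla^2U|^2-\operatorname{div}Y&\ge(x-sq)^2+\frac{(\Delta U+x)^2}{n-1}+\Theta\Delta U\ge\frac{(sq+\Delta U)^2}n+\Theta\Delta U\\&\ge\frac{(sq+U)^2}{2n}+\Theta U-C(\Delta U-U)^2.\end{aligned}$$
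If $s=q/U$, then $\Theta U=q^2$ and $(sq+U)^2\ge4q^2$. If $s=2\sqrt n$, the first term alone is at least $2q^2$. □

## 3. A RELATIVE OBSTRUCTION

Let $F:M\to B$ be as in Definition 1.2 and put $\Gamma=\pi_1(B)$. This group is torsion-free. Give $B$ a piecewise Riemannian metric and take $F$ to be Lipschitz. Fix a summand $N$, a copy $\widetilde N\subset\widetilde B$ over which $\widetilde F$ has non-zero degree, and its stabilizer $\Gamma_N\cong\pi_1(N)$. A tilde over a subset of $M$ denotes its preimage in $\widetilde M$.

We use the following standard index theorem for Callias operators, compare [17]. Let $X^n$ be a spin manifold with cylindrical end. Let $\Phi:X\to\mathbb R^n$ be Lipschitz, constant along the rays of the end, and such that $|\Phi|^2-n|d\Phi|\ge1$ there. Then $D+i\Phi\cdot$ is an odd Fredholm operator on the spinor bundle of $TX\oplus\mathbb R^n$, and its index is $\pm\deg(\Phi,0)$. Suppose this degree is not zero. The Schrödinger–Lichnerowicz formula and Kato's inequality show that the length $w$ of a non-zero element of the kernel satisfies
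$$\int_X\big(4|dw|^2+(\mathrm{Scal}+4|\Phi|^2-4n|d\Phi|)w^2\big)\,dV\le0.\tag{6}$$

**Proposition 3.1.** *Let $\Omega\subset M$ be open. Suppose that the stabilizer of each component of $\widetilde\Omega$ meets $\Gamma_N$ in a subgroup of infinite index in $\Gamma_N$. Let $\beta:M\to[0,1]$ be smooth with support in $\Omega$, and let $0<\eta<1$. Then there is a compact domain $K\subset\widetilde M$ such that for every metric $\hat g\ge g$ and every measure $m$ on $K$ some non-zero $v\in C_c^\infty(\operatorname{int}K)$ satisfies*
$$\int\Big(4|dv|_{\hat g}^2+\big(S(\hat g,m)+(2\beta-1)_+^2-8n|d\beta|_g\big)v^2\Big)dm\le\eta\int v^2dm.$$

*Proof.* Fix $o\in\widetilde B$. For large $r$ choose a smooth $b:\widetilde M\to[0,2]$ with $|db|\le C/r$ which equals $2$ where $d(\widetilde F,o)\le r$ and is supported where $d(\widetilde F,o)<2r$. No point lies in more than $e^{Cr}$ supports of its translates $b_\gamma$. The loss in Proposition 2.3 is thus $O(r^{-1/2})$. Fix $r$ so that it is at most $\eta/4$.

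The group $\Gamma$ acts freely and cocompactly on the nerve of these supports. Since $\widetilde B$ is contractible, there is an equivariant Lipschitz map from the nerve to $\widetilde B$. Any functions with $(b_\gamma-1)_+\le b_\gamma'\le b_\gamma$ give barycentric coordinates $b'_\gamma/\sum b'_{\gamma'}$, and hence a map $F'$ into $\widetilde B$ with $|dF'|\le C\max|db'_\gamma|$. Interpolate linearly from $b'_\gamma$ to $b_\gamma$ and continue with an equivariant homotopy. This joins $F'$ to $\widetilde F$ by a homotopy whose tracks have diameter at most some $\rho$ independent of the $b'_\gamma$.

Identify a closed ball $E\subset\widetilde N$ free of wedge points with the unit ball of $\mathbb R^n$. By excision and van Kampen's theorem, the inclusion of $\partial E$ into $\widetilde N\setminus\operatorname{int}E$ is a homotopy equivalence. Hence there is a locally Lipschitz retraction $\pi:\widetilde B\to E$ which maps the complement of $E$ into $\partial E$.

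For a component $\Omega'$ of $\widetilde\Omega$ let $T$ be the closed $\rho$-neighborhood of $\widetilde F(\Omega'\cap\operatorname{supp}\beta)$. The stabilizer of $\Omega'$ acts cocompactly on $T$. If $T$ contained $\widetilde N$, finitely many cosets of this stabilizer would cover $\Gamma_N$, contrary to the assumption. So a diffeomorphism of $\widetilde N$, compactly supported away from the wedge points, moves $T$ off $E$. Composing it with $\pi$ gives a map $\pi_{\Omega'}:\widetilde B\to E$ with $|\pi_{\Omega'}|=1$ on $T$. Only finitely many of the sets $T$ meet $E$, and for the others we take $\pi_{\Omega'}=\pi$. Thus outside some compact set $E'\supset E$ all $\pi_{\Omega'}$ agree with $\pi$.

Let $\xi:\widetilde B\to[0,1]$ be Lipschitz, compactly supported and equal to $1$ on $E'$. Choose a smooth compact domain $K_0\subset\widetilde M$ whose interior contains all points mapped within distance $\rho$ of $\operatorname{supp}\xi$. Let $K$ be a smooth compact domain with $K_0$ in its interior.

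Suppose the conclusion fails for $(\hat g,m)$. Use (2) with a first Dirichlet eigenfunction on each component of $K$, and then Proposition 2.3. For any $\delta>0$ we obtain $g'\ge g$, $m'$ and $F'$ on $K_0$ with
$$S(g',m')\ge\frac\eta4-(2\beta-1)_+^2+8n|d\beta|_g,\qquad|dF'|_{g'}\le\delta.$$
Put $\Phi_0=(1-\beta)\,\pi\circ F'+\beta\,\pi_{\Omega'}\circ F'$ on each $\Omega'$, and $\Phi_0=\pi\circ F'$ elsewhere. Then
$$|\Phi_0|\ge2\beta-1,\qquad|d\Phi_0|\le2|d\beta|_g+C\delta,$$
with $C$ independent of $\delta$. Where $F'\notin E'$ we have $|\Phi_0|=1$ and $|d\Phi_0|\le C\delta$. The map $\Phi_0:\partial K_0\to\partial E$ is homotopic to $\pi\circ\widetilde F$, so its degree is not zero.

For $R\ge1$ put $\Phi=h\Phi_0$, where $1/h=\xi\circ F'+(1-\xi\circ F')/R$. Then $h\ge1$, $|dh|\le C\delta h^2$, and $h=1$ where $F'\in E'$. For small $\delta$ it follows that
$$S(g',m')+4|\Phi|^2-4n|d\Phi|>0$$
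on $K_0$, for every $R$. Attach a cylindrical end to $K_0$. Extend $g'$ and $m'$ so that far out they are a product metric and its volume measure, and extend $\Phi$ constantly along the rays. For large $R$ the inequality holds on the end as well. By (1) this contradicts (6). □

## 4. FUNCTIONS OF SMALL ENERGY

In this section we consider a sequence of Riemannian manifolds $M$, each with a measure $m_0$, a smooth function $\Sigma\ge0$ and a covering $\widetilde M$ on which a torsion-free group $\Gamma$ acts freely with quotient $M$. The index of the sequence is suppressed. The symbol $o(1)$ refers to it, constants $C$ do not depend on it, and we pass to subsequences freely. Integrals, $L^2$-norms $\|\cdot\|$ and volumes $|\cdot|$ refer to $m_0$. For Lipschitz functions on $M$ or $\widetilde M$ put
$$\mathcal E(u)=\int|du|^2+\Sigma u^2,\qquad\mathcal E_1(u)=\mathcal E(u)+\|u\|^2,\qquad\mathcal R(u)=\mathcal E(u)/\|u\|^2.$$
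Let $\rho_l$ be the infimum of $\max_i\mathcal R(u_i)$ over all non-zero functions $u_1,\dots,u_l$ on $M$ whose pairwise products vanish, and let $\rho_0=0$. We assume that for some fixed $l$
$$\rho_l\to0,\qquad\rho_{l+1}\to\infty.\tag{7}$$

**Lemma 4.1.** *There are Lipschitz functions $\chi_1,\dots,\chi_l:M\to[0,1]$ such that the sets $D_i=\{\chi_i>0\}$ are disjoint and*
$$\mathcal E(\chi_i)+|\{0<\chi_i<1\}|=o(|D_i|).$$
*If $c_i(u)$ is the mean of $u$ over $D_i$, then uniformly in $u$*
$$\Big\|u-\sum c_i(u)\chi_i\Big\|^2\le o(1)\,\mathcal E_1(u).\tag{8}$$

*Proof.* Take $\phi_1,\dots,\phi_l\ge0$ with vanishing products and $\mathcal R(\phi_i)\to0$. Suppose $\int|dw|^2\phi_i^2\le C\|\phi_i\|^2$. We claim that $w$ concentrates at its median for the probability measure proportional to $\phi_i^2m_0$. Otherwise, for suitable $s$, both functions $\phi_i\min(1,(w-s)_\pm)$ have bounded $\mathcal R$. Replacing $\phi_i$ by them contradicts $\rho_{l+1}\to\infty$.

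Apply this to $w=\log\phi_i$ and scale $\phi_i$ so that its median is $1$. Then $\chi_i=\min(1,(4\phi_i-1)_+)$ has the first property.

Now let $\mathcal E_1(u)=1$. The claim also holds with the $\chi_i$ in place of the $\phi_i$, and we apply it to $w=\|\chi_i\|u$. It gives constants $s_i=O(1/\|\chi_i\|)$ such that, for $u'=|u-\sum s_i\chi_i|$, the function $\|\chi_i\|u'$ tends to zero in normalized measure on $D_i$. Suppose $\|u'\|\ge(l+1)\delta$ for a fixed $\delta>0$. Then the $l+1$ functions
$$\Big(u'-\delta\sum\chi_i/\|\chi_i\|\Big)_+,\qquad\big(\delta\chi_i/\|\chi_i\|-u'\big)_+$$
have vanishing products and bounded $\mathcal R$, which is impossible. So $\|u'\|\to0$. This implies (8), because the means give the best approximation by combinations of the $1_{D_i}$. □

We call the $D_i$ the *pieces*. By (8), if $|E\cap D_i|=o(|D_i|)$ for all $i$, then
$$\int_Eu^2\le o(1)\,\mathcal E_1(u).\tag{9}$$
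For the rest of the section fix one piece $D$, with function $\chi$.

**Lemma 4.2.** *Let $e\ge0$ be a bounded function with $\int e\le C_0|D|$, and let $t\ge t_0=2C_0+1$, where $t$ may vary along the sequence. There is a Lipschitz function $\vartheta:M\to[0,1]$ such that $|D\cap\{\vartheta\ne1\}|=o(|D|)$ and*
$$\int|d\vartheta|^2\le\frac{C|D|}t,\qquad\int(e\vartheta^2+|d\vartheta|^2)u^2\le Ct\,\mathcal E_1(u)\quad\text{for all }u.$$

*Proof.* Let $z\ge0$ solve $\Delta_{m_0}z+z=e$ and put $\vartheta=\min(1,(2-z/t)_+)$. Testing the equation with $\min(z,s)$ gives $\int|d\min(z,s)|^2\le sC_0|D|$, and hence the first inequality. Testing with $u^2/(z+t)$ gives
$$\int\Big(\frac e{z+t}+\frac{|dz|^2}{2(z+t)^2}\Big)u^2\le\int u^2+2|du|^2,$$
and hence the second. The function $\chi\min(z,t_0)$ has $\mathcal E_1\le C|D|$, and its mean over $D$ is at most $C_0$. So (8) shows that $|D\cap\{z\ge t_0\}|=o(|D|)$. □

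A compactly supported Lipschitz function $\psi$ on $\widetilde M$ defines an equivariant map $\Psi:\widetilde M\to\ell^2(\Gamma)$ by $\Psi(x)(\gamma)=\psi(\gamma^{-1}x)$. The functions
$$\bar\psi=|\Psi|,\qquad e_\psi=|d\Psi|^2=\sum_\gamma|d(\psi\circ\gamma)|^2$$
descend to $M$. We have $\|\bar\psi\|=\|\psi\|$ and $|d\bar\psi|^2\le e_\psi$. For a Lipschitz function $h\ge0$ on $M$, the *truncation of $\psi$ at $h$* is $\psi'=\psi\min(1,h/\bar\psi)$. Polar coordinates in $\ell^2(\Gamma)$ show that
$$\bar\psi'=\min(\bar\psi,h),\qquad e_{\psi'}\le e_\psi+|dh|^2.$$

Let $\mathcal L$ be the space of those $\psi$ which vanish outside $\widetilde D$. By (8),
$$\psi\in\mathcal L,\quad\|\psi\|^2=|D|,\quad\mathcal R(\psi)\le C\quad\Longrightarrow\quad\|\bar\psi-\chi\|^2=o(|D|).\tag{10}$$
The *spectral profile* of the piece is the non-increasing function
$$\mathcal V(\lambda)=\inf\big\{|\{\psi\ne0\}|:\psi\in\mathcal L,\ \mathcal R(\psi)<\lambda\big\}\in(0,\infty].$$
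After passing to a subsequence the piece has one of three types.

* *Type I:* $\mathcal V(\lambda)=\infty$ for some fixed $\lambda>0$.
* *Type II:* $\mathcal V(\lambda)$ is eventually finite for each $\lambda>0$, and $\mathcal V(\lambda)/\mathcal V(\lambda')$ has a finite limit for all rational $0<\lambda<\lambda'$.
* *Type III:* $\mathcal V(\lambda)$ is eventually finite for each $\lambda>0$, and one of these ratios tends to infinity.

We use the theorem of Breuillard, Green and Tao [2, Theorem 1.6 and Corollary 1.7] in the following form. *A finite symmetric subset $A$ of a torsion-free group with $\#A^2\le C\#A$ is covered by $C'$ cosets of a nilpotent subgroup, where $C'$ depends only on $C$.*

**Proposition 4.3.** *Let $D$ be of type II. There are a nilpotent subgroup $\Lambda\subset\Gamma$, an open set $\Omega\subset D$ and a smooth $\beta:M\to[0,1]$ supported in $\Omega$ such that*

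1. *the stabilizer of each component of $\widetilde\Omega$ has a subgroup of finite index which is conjugate into $\Lambda$,*
2. *$|D\cap\{\beta<3/4\}|=o(|D|)$, and $\int|d\beta|u^2\le o(1)\mathcal E_1(u)$ uniformly in $u$.*

*Proof. Step 1: A Poincaré inequality.* Subdividing $[1,2]$ we find $\lambda<\lambda'$ with $\lim\mathcal V(\lambda)/\mathcal V(\lambda')<2$. Choose a smooth bounded domain $O\subset\widetilde D$ with $|O|<2\mathcal V(\lambda')$ on which $\mathcal E$ has first Dirichlet eigenvalue $\lambda_O<\lambda$. Let $\phi\ge0$ be the eigenfunction with $\|\phi\|^2=|D|$. For all $u$,
$$\mathcal E(\phi u)=\lambda_O\|\phi u\|^2+\int\phi^2|du|^2.\tag{11}$$
If $s$ is a median of $u$ on $O$ with respect to $m_0$, then each of $\phi(u-s)_\pm$ is non-zero on a set of volume less than $\mathcal V(\lambda')$. Hence
$$(\lambda'-\lambda)\int\phi^2(u-s)^2\le\int\phi^2|du|^2.\tag{12}$$

*Step 2: An almost constant map.* Choose $\psi\ge0$ in $\mathcal L$ with $\|\psi\|^2=|D|$ and $\mathcal R(\psi)<10^{-7}(\lambda'-\lambda)$. Since $D$ is of type II, we can arrange $|\{\psi\ne0\}|\le C\mathcal V(\lambda')$. Testing the equation of $\phi$ with $\phi(1-2/\bar\phi)_+$ and using (10) gives
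$$\int_{\bar\phi>2}|d\bar\phi|^2\le\lambda\int\bar\phi(\bar\phi-2)_+=o(|D|).$$
Replace $\psi$ by its truncation at $\min(1,(3-\bar\phi)_+)$. Then $\bar\psi\le1$, still $\|\bar\psi-\chi\|^2=o(|D|)$, and
$$\int_{\widetilde M}\phi^2|d\Psi|^2=\int_M\bar\phi^2e_\psi\le9\int_Me_\psi\le10^{-6}(\lambda'-\lambda)|D|.$$
Applying (12) to each coordinate, we find $\Psi_0\in\ell^2(\Gamma)$ with $\int\phi^2|\Psi-\Psi_0|^2\le10^{-6}|D|$. In particular $|\Psi_0|\ge0.99$.

Let $O'=O\cap\{|\Psi-\Psi_0|<0.01\}$. By (11) the function $\phi\,(0.01-|\Psi-\Psi_0|)_+$ has $\mathcal R<\lambda'$, so $|O'|\ge\mathcal V(\lambda')$. Since $\int_{O\setminus O'}\phi^2\le0.01|D|$, the image of $O'$ in $M$ has volume at least $|D|/2$ by (10).

*Step 3: A nilpotent subgroup.* Let $A=\{\gamma:|\gamma\Psi_0-\Psi_0|\le0.02\}$. Each orbit meets $O'$ in at most $\#A$ points, so $\#A\ge\mathcal V(\lambda')/|D|$. Averaging over the image of $O'$, we find $x\in O'$ such that $\xi=\Psi(x)$ satisfies $\#\operatorname{supp}\xi\le C\#A$. For $\gamma\in A^2$ we have $|\gamma\xi-\xi|\le0.06$, and so $\langle\gamma\xi,\xi\rangle\ge|\xi|^2/2$. On the other hand $\xi\ge0$ and
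$$\sum_{\gamma\in\Gamma}\langle\gamma\xi,\xi\rangle=\|\xi\|_{\ell^1}^2\le\#\operatorname{supp}\xi\cdot|\xi|^2.$$
Thus $\#A^2\le C\#A$. By [2] there is a nilpotent subgroup $\Lambda_0$ such that $A'=\Lambda_0\cap A^2$ has at least $\#A/C$ elements.

The same $\ell^1$-estimate applies to the restriction $\xi'$ of $\xi$ to a coset $\Lambda_0\gamma$. If $\#\operatorname{supp}\xi'<\#A'/4$, it shows that the average of $\langle\gamma'\xi',\xi'\rangle$ over $\gamma'\in A'$ is at most $|\xi'|^2/4$. The other cosets, of which there are at most $C$, therefore carry at least a quarter of $|\xi|^2$. For every $x'\in O'$ the restriction of $\Psi(x')$ to their union has norm at least $1/3$.

Consequently there is one coset $\Lambda_0\gamma_0$ with the following property. The points of $D$ having a lift $x'$ for which $\Psi(x')$ has norm at least $1/C$ on this coset fill a volume of at least $|D|/C$. Put $\Lambda=\gamma_0^{-1}\Lambda_0\gamma_0$, so that this coset is $\gamma_0\Lambda$.

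*Step 4: The set $\Omega$.* Let $h_1\ge h_2\ge\dots$ be the norms of the restrictions of $\Psi$ to the left cosets of $\Lambda$, in decreasing order and completed by zeros. They are Lipschitz functions on $M$ with $h_p\le p^{-1/2}$ and $\mathcal E_1(h_p)\le C|D|$. By (8) each $h_p$ converges in normalized measure on $D$ to a constant $s_p$. Step 3 gives $s_1>0$, so $s_p>s_{p+1}$ for some $p$.

Put $\Omega=\{h_p>h_{p+1}\}$. On $\widetilde\Omega$ the set of the $p$ heaviest cosets is equivariant and locally constant. The stabilizer of a component permutes these cosets, which proves the first assertion.

Put $\beta_0=\min\big(1,(4\frac{h_p-h_{p+1}}{s_p-s_{p+1}}-1)_+\big)$. Apply Lemma 4.2 to $e=|d\beta_0|^2$ with a fixed $t$, and let $\beta=\vartheta\beta_0$. Then $\int|d\beta|^2u^2\le C\mathcal E_1(u)$ and $|D\cap\{\beta\ne1\}|=o(|D|)$. The Cauchy–Schwarz inequality and (9) give the second assertion. It persists after mollifying $\beta$. □

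**Proposition 4.4.** *Let $D$ be of type III. There is a constant $\lambda>0$ such that for every sequence $t\to\infty$ there are smooth functions $\psi\ge0$ in $\mathcal L$ with*

1. *$\bar\psi\le2$, $\|\bar\psi-\chi\|^2=o(|D|)$ and $\mathcal E(\psi)\le(\lambda+o(1))|D|$,*
2. *$\int e_\psi u^2\le Ct\,\mathcal E_1(u)$ for all $u$ on $M$,*
3. *$|\mathcal E(\psi,u)-\lambda\int\psi u|^2\le o(|D|)\,\mathcal E_1(u)$ uniformly in $u\in\mathcal L$.*

*Proof.* Bisection and a diagonal argument give $\lambda>0$ and sequences $\lambda_\pm\to\lambda$ with $\mathcal V(\lambda_-)/\mathcal V(\lambda_+)\to\infty$. Choose $\psi\ge0$ with $\mathcal R(\psi)<\lambda_+$, $\|\psi\|^2=|D|$ and $|\{\psi\ne0\}|\le2\mathcal V(\lambda_+)$. Truncate it at $\chi$, and then multiply it by the function $\vartheta$ which Lemma 4.2 provides for $e=e_\psi$. This gives the first two assertions and does not enlarge $\{\psi\ne0\}$.

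For the third, normalize $\|\psi\|=1$ and let $u\ge0$ with $\mathcal E_1(u)=1$. The form $Q=\mathcal E-\lambda_-\|\cdot\|^2$ is non-negative on functions which are non-zero on a volume less than $\mathcal V(\lambda_-)$, and $Q(\psi)\to0$. Put $s^2=2/\mathcal V(\lambda_-)$. Then $\|\min(\psi,s)\|\to0$, and
$$\mathcal E(\min(\psi,s))\le\mathcal E(\psi)-\mathcal E((\psi-s)_+)\le\mathcal E(\psi)-\lambda_-\|(\psi-s)_+\|^2\to0.$$
Write $u=u_1+u_2$ with $u_2=\min(u,(s-\psi)_+)$. Both summands have bounded $\mathcal E_1$. Since $u_2$ vanishes where $\psi\ge s$, we have $Q(\psi,u_2)\to0$. The functions $\psi$ and $u_1$ vanish outside $\{\psi\ne0\}\cup\{u>s\}$, a set of volume less than $\mathcal V(\lambda_-)$. So $Q\ge0$ on their span, and $Q(\psi,u_1)^2\le Q(\psi)Q(u_1)\to0$.

Finally we approximate $\psi$ by smooth non-negative functions in $\mathcal L$, in $W^{1,p}$ for some $p>n$. This preserves all three assertions. □

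## 5. LOWER BOUND FOR $\kappa_c$

**Theorem 5.1.** *For $n\ge3$, $k\ge0$ and $c>1/4$ there is $\varepsilon=\varepsilon(n,k,c)>0$ with the following property. Suppose that $M^n$ dominates $N_1,\dots,N_a$ and has a metric with*
$$\mu_k(L^c_g)>0,\qquad \mu_0(L^c_g)\ge-\varepsilon\,\mu_k(L^c_g).$$
*Then $a\le k$, and each $N_s$ has virtually nilpotent fundamental group and is homeomorphic to an infranilmanifold.*

*Proof.* A closed aspherical manifold with virtually nilpotent fundamental group is homeomorphic to an infranilmanifold. This holds by [4] for $n\ge5$, by [5, Section 11.5] for $n=4$, and by geometrization for $n=3$. Assume the theorem is false. Then there is a sequence of examples, with numbers $\varepsilon>0$, such that $\mu_0\ge-c\varepsilon$ and $\mu_k/\varepsilon\to\infty$, and in each of which $a>k$ or some $\pi_1(N_s)$ is not virtually nilpotent.

*Step 1: The pieces.* Let $e^{-2cf}$ be a first eigenfunction of $L^c_g$, and put $m_0=e^{-f}dV_g$. Then $S(g,m_0)=\mu_0/c+(4c-1)|df|^2$, so that
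$$\Sigma:=S(g,m_0)+\varepsilon\ge(4c-1)|df|^2.\tag{13}$$
By (1) we have $4c\,\mathcal E(u)\ge\int(|dw|^2+c\,\mathrm{Scal}\,w^2)dV_g$ for $w=ue^{-f/2}$. Hence $\rho_{k+1}\ge\mu_k/4c$. Along a subsequence there is $l\le k$ such that $\rho_l/\varepsilon$ is bounded and $\rho_{l+1}/\varepsilon\to\infty$. Rescale the metrics so that $\varepsilon\to0$ and (7) holds. Section 4 now applies.

For the pieces of type II take $\Lambda_i$, $\Omega_i$ and $\beta_i$ from Proposition 4.3, and put $\Omega=\bigcup\Omega_i$ and $\beta=\sum\beta_i$. There is a summand $N$ such that no conjugate of any $\Lambda_i$ contains a subgroup of finite index in $\pi_1(N)$. This is clear if some $\pi_1(N_s)$ is not virtually nilpotent. Otherwise $a>l$. By Kurosh's theorem a non-cyclic nilpotent subgroup of the free product $\Gamma$ is conjugate into exactly one factor, so each $\Lambda_i$ rules out at most one summand. Thus Proposition 3.1 applies to $N$, $\Omega$ and $\beta$.

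By (8), (9) and Proposition 4.3 there is a sequence $\delta\to0$ with $\delta\ge\varepsilon$ such that for all $u$
$$\mathcal E_1\Big(u-\sum c_i(u)\chi_i\Big)\le2\mathcal E(u)+\delta\mathcal E_1(u),\qquad\int\Big(|d\beta|+\sum(1_{D_i}-\chi_i)\Big)u^2\le\delta\mathcal E_1(u).$$
Put $\tau=\delta^{1/2}$ and $t=\tau^{-1/4}$. For the pieces of type III take $\lambda_i$ and $\psi_i$ from Proposition 4.4. Write $e_i=e_{\psi_i}$ and $e=\sum e_i$. Sums involving these quantities run over the pieces of type III.

*Step 2: A change of measure.* Splitting $u$ into $\sum c_i(u)\chi_i$ and the remainder, we get
$$\int e_iu^2\le\Big(1+\frac1t\Big)c_i(u)^2\int e_i+Ct^2\big(\mathcal E(u)+\delta\|u\|^2\big).$$
After enlarging $C$, the first term on the right can be replaced by $\lambda_i'\int\chi_iu^2$ with $\lambda_i'\to\lambda_i$. Since $\tau t^2\to0$, the continuous function
$$\sigma=\tau\sum(2\lambda_i+1/t)(e_i-\lambda_i'\chi_i)+8n|d\beta|$$
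satisfies $\int\sigma u^2\le\frac12\mathcal E(u)+C\delta\|u\|^2$. Let $\varphi>0$ be a first eigenfunction of $2\Delta_{m_0}+\Sigma/2-\sigma$, with $\sigma$ smoothed up to an error $\delta$. By (2) the measure $m=\varphi m_0$ satisfies
$$S(g,m)\ge\sigma+\tfrac12\Sigma+|d\log\varphi|^2-C\delta.\tag{14}$$

*Step 3: Stretching.* Let $K$ be the domain given by Proposition 3.1 for $\eta=\delta$. Enumerate as $\psi_\alpha$ the translates $\psi_i\circ\gamma$ whose supports meet $K$. Let $I_i$ be the set of indices coming from $\psi_i$, and put $\lambda_\alpha=\lambda_i$ for $\alpha\in I_i$. Extend $g$, $m$ and the $\psi_\alpha\ge0$ from $K$ to a closed manifold. Starting from $g_1=g$, use Lemma 2.2 to solve in turn, in the metric $g_\alpha$,
$$\operatorname{div}_m\frac{\nabla U_\alpha}{W_\alpha}=\lambda_\alpha(U_\alpha-2\psi_\alpha),\qquad W_\alpha=\sqrt{1+\tau|dU_\alpha|^2},\tag{15}$$
and put $g_{\alpha+1}=g_\alpha+\tau\,dU_\alpha^2$. Note that $U_\alpha\ge0$. Call the final metric $\hat g$.

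Apply Lemma 2.1 with $p=1$ and $u=\sqrt\tau\,U_\alpha$. It shows that step $\alpha$ changes $S(\cdot,m)$ by at least $J_\alpha-2\tau\lambda_\alpha|d\psi_\alpha|_g^2$, where
$$J_\alpha=G_\alpha+\tau\lambda_\alpha^2(U_\alpha-2\psi_\alpha)^2+2\tau\lambda_\alpha W_\alpha^{-1}|d(U_\alpha-\psi_\alpha)|^2_{g_\alpha}\ge0.$$
Take $v$ from Proposition 3.1 with $\int v^2dm=1$ and put $w=|v|\sqrt\varphi$, so that $\|w\|=1$. From (14) and $\delta=o(\tau)$ we obtain
$$\begin{aligned}\int4|dv|_{\hat g}^2\varphi+\Big(\frac\Sigma2+|d\log\varphi|^2+(2\beta-1)_+^2+\frac\tau te+\sum_\alpha J_\alpha\Big)w^2\\ \le2\tau\sum\lambda_i^2\int_{\widetilde D_i}w^2+o(\tau).\end{aligned}\tag{16}$$
We will show that the terms $J_\alpha$ alone exceed the right-hand side.

*Step 4: Localization.* Put
$$\omega=\sum\log W_\alpha,\qquad G=\sum G_\alpha,\qquad\Xi^2=\Sigma+|d\log\varphi|^2+G.$$
Then $g\le g_\alpha\le\hat g\le e^{2\omega}g$. Lemma 2.1 and the Cauchy–Schwarz inequality give $|d\omega|_{\hat g}^2\le2\omega G$, and the same bound holds for each partial sum of $\omega$. From $\log W\le W-1/W$ we get
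$$\omega\le C\sum J_\alpha+2\tau e.\tag{17}$$
So (16) implies $\int\Xi^2w^2\le C\tau$ and $\int\omega w^2\le C\tau t\to0$. Consequently $w_0=(1-\omega)_+w$ satisfies $\|w-w_0\|\to0$ and, in the original metric, $\mathcal E(w_0)\le C\tau$.

Let $w_i$ be the truncation of $w_0$ at $c_i(\bar w_0)\chi_i$. Then
$$\mathcal E(w_i)\le C\tau,\qquad\bar w_i^2\le1_{D_i}/|D_i|,\tag{18}$$
and $\|w-\sum_{i\ge1}w_i\|\to0$ by (8). Let $p_i=\lim\|w_i\|^2=\lim\int_{\widetilde D_i}w^2$, so that $\sum p_i=1$. For a piece of type I we have $p_i=0$, because $\mathcal E(w_i)\to0$. For a piece of type II we have $p_i=0$ by (18) and the term $(2\beta-1)_+^2$ in (16).

Fix a piece of type III and write $\lambda=\lambda_i$. Regard $U=(U_\alpha)$ and $\psi=(\psi_\alpha)$, $\alpha\in I_i$, as vector-valued functions. Put $P=\omega/\tau+|U|^2$. By (17) we have $P+G/\tau\le C(\tau^{-1}\sum J_\alpha+e+1)$. Hence (16) and (18) give $\int(P+G/\tau)w_i^2\le C$. Where $\omega\le1$ we have
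$$|dU|^2\le CP,\qquad|dP|^2\le CP(P+G/\tau).$$
Let $\zeta$ be the product of $w_i$ with the cut-off which equals $1$ for $P\le\sqrt t$, vanishes for $P\ge t$, and is affine in $\log P$ in between. Then $\|\zeta\|^2\to p_i$ and
$$\int(1+P+|d\psi|^2)\zeta^2\le C,\qquad\int(1+P)(|d\zeta|^2+\Xi^2\zeta^2)\le Ct\tau+\frac C{(\log t)^2}\to0.\tag{19}$$
On $\{\zeta\ne0\}$ we have $\omega\le\tau t\to0$. So there, uniformly in $\alpha$, $g_\alpha=(1+o(1))g$ and $W_\alpha=1+o(1)$. Moreover, by (13), the logarithmic derivatives of $W_\alpha$ and of the ratios of $m$, $m_0$ and $dV_{g_\alpha}$ are at most $C\Xi$ on this set.

*Step 5: $U$ is close to $\psi$.* Let $z$ be either $U-\psi$ or $\psi$. Then $|z|^2\le C(1+P)$ and $\int|dz|^2\zeta^2\le C$. Multiply (15) by $z_\alpha\zeta^2$, integrate against $m_0$ and sum over $I_i$. The terms containing $d\zeta$ or $d\log\varphi$ tend to zero by (19), and so
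$$\int\big(\langle dU,dz\rangle+\lambda\langle U-2\psi,z\rangle\big)\zeta^2\to0.\tag{20}$$

By Proposition 4.4 and the Riesz representation theorem, $\mathcal E(\psi_i,u)-\lambda\int\psi_iu=\mathcal E_1(r,u)$ for all $u\in\mathcal L$, where $\mathcal E_1(r)=o(|D_i|)$. By (18) the translates $r_\alpha$ of $r$ satisfy
$$\int\sum_\alpha\big(|dr_\alpha|^2+(1+\Sigma)r_\alpha^2\big)\zeta^2\le\mathcal E_1(r)/|D_i|\to0.$$
Test the translated identities with $z_\alpha\zeta^2$ and use (19) again. This yields
$$\int\big(\langle d\psi,dz\rangle-\lambda\langle\psi,z\rangle\big)\zeta^2\to0.\tag{21}$$
For $z=U-\psi$ the difference of (20) and (21) is
$$\int\big(|d(U-\psi)|^2+\lambda|U-\psi|^2\big)\zeta^2\to0.\tag{22}$$
Proposition 4.4 and (18) give $\int|\psi|^2\zeta^2\to p_i$. Combining this with (22), and with (21) for $z=\psi$, we find
$$\int|U-2\psi|^2\zeta^2\to p_i,\qquad\int|dU|^2\zeta^2\to\lambda p_i.\tag{23}$$

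*Step 6: The gain.* On $\{\zeta\ne0\}$ equation (15) gives
$$\Delta_{g_\alpha}U_\alpha-\lambda U_\alpha=-2\lambda(U_\alpha-\psi_\alpha)+o(1)(U_\alpha-2\psi_\alpha)+O(\Xi|dU_\alpha|).$$
Hence $\int\sum_{I_i}(\Delta_{g_\alpha}U_\alpha-\lambda U_\alpha)^2\zeta^2\to0$. Apply Lemma 2.4 to each $U_\alpha$ in the metric $g_\alpha$, multiply by $\zeta^2$, integrate and sum. After integration by parts the divergence terms contribute at most $C\int P(\zeta|d\zeta|+\Xi\zeta^2)$ in absolute value, which tends to zero by (19). Since $G_\alpha\ge\tau W_\alpha^{-4}|\nabla^2U_\alpha|^2_{g_\alpha}$, we conclude from (23) that
$$\liminf\frac1\tau\int\sum_{\alpha\in I_i}J_\alpha\zeta^2\ge\Big(1+\frac2n\Big)\lambda_i^2p_i+\lambda_i^2p_i.$$
Now $\zeta\le w$. Summing over the pieces of type III and comparing with (16) gives
$$\Big(2+\frac2n\Big)\sum\lambda_i^2p_i\le2\sum\lambda_i^2p_i.$$
This is impossible, because the $\lambda_i$ are positive and the $p_i$ of these pieces add up to $1$. □

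**Corollary 5.2.** *For $n\ge3$ and $k\ge1$ there is $\varepsilon(n,k)>0$ such that every closed aspherical Riemannian $n$-manifold with $\mathrm{Scal}\ge-\varepsilon(n,k)\lambda_k$ is homeomorphic to an infranilmanifold.*

*Proof.* For $c=1$ the hypothesis gives $\mu_0\ge-\varepsilon\lambda_k$ and $\mu_k\ge(1-\varepsilon)\lambda_k$. Apply Theorem 5.1 to the identity map. □

**Corollary 5.3.** *Let $c>1/4$ and $M=N_1\#\cdots\#N_a\#X$, where the $N_s$ are oriented and aspherical and $X$ is a closed spin manifold of positive scalar curvature. If all $N_s$ are infranilmanifolds, then $\kappa_c(M)=a$. If some $\pi_1(N_s)$ is not virtually nilpotent, then $\kappa_c(M)=\infty$.*

*Proof.* The lower bounds follow from Theorem 5.1. An infranilmanifold has metrics of diameter $1$ whose curvature tends to zero. For these $\lambda_1$ is bounded below [11], so $\kappa_c\le1$. The disjoint union of $X$ and the $N_s$ therefore has $\kappa_c\le a$. By [1, Theorem 3.1], for any $c>0$, a surgery of codimension at least three can be performed so that any given finite number of eigenvalues of $L^c_g$ change arbitrarily little. Connected sums are such surgeries. □

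## 6. MISCELLANEA

### 6.1. The Conformal Laplacian.
For a metric of constant scalar curvature we have $\mu_k=\lambda_k+c\,\mathrm{Scal}$. So for such metrics, which exist in every conformal class, Theorem 5.1 holds for the Conformal Laplacian as well. For general metrics it does not.

**Proposition 6.1.** *Let $M$ be the mapping torus of a linear automorphism of $T^{n-1}$. Then $\kappa_{c_n}(M)<\infty$. If the automorphism has an eigenvalue off the unit circle, then $\kappa_c(M)=\infty$ for all $c>1/4$.*

*Proof.* In the second case $\pi_1(M)$ has exponential growth, so Theorem 5.1 applies.

For the first claim take $g=ds^2+r^2h_s$, where the $h_s$ are translation invariant metrics of unit volume. The scalar curvature depends only on $s$, and not on $r$. On functions of $s$ the Conformal Laplacian has the form $Q(u)=\int(u'^2+c_n\mathrm{Scal}\,u^2)\,ds$. Choose points $s_1,\dots,s_k$ on the circle so densely that $Q(u)+C\sum u(s_i)^2$ is coercive on $H^1(S^1)$ for some $C$.

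For a positive function $\varrho(s)$, conformal covariance identifies this part of the spectrum for the metric $\varrho g$ with the spectrum of $Q$ relative to $\int\varrho u^2ds$. Let $\varrho\,ds$ tend to $\sum\delta_{s_i}$. Then $\int\varrho u^2ds\to\sum u(s_i)^2$ uniformly on the unit ball of $H^1(S^1)$. So the first $k$ eigenvalues stay bounded and the next one tends to infinity. For fixed $\varrho$ the rest of the spectrum tends to infinity as $r\to0$. Rescaling gives $\kappa_{c_n}(M)\le k$. □

Gromov [8] asked how the meaning of positivity of $\Delta+c\cdot\mathrm{Scal}$ depends on $c$. For the count of small eigenvalues there are thus at least three regimes: $c<c_n$, $c=c_n$ and $c>1/4$. Our proof does not cover $c_n<c\le1/4$, and it does not decide whether $\kappa_{c_n}$ can be infinite.

### 6.2. Smooth structures.
Homeomorphism cannot be replaced by diffeomorphism in Theorem 5.1. Exotic 7-spheres carry positive scalar curvature. By Corollary 5.3 the connected sum of such a sphere with $T^7$, which is an exotic torus, has $\kappa_c=1$.
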